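# The Betti numbers of the Milnor fiber of a hyperplane arrangement are not combinatorial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two arrangements of 16 hyperplanes in $\mathbb C^5$, defined over $\mathbb Q$, whose intersection lattices are isomorphic and whose Milnor fibers have different Betti numbers. The same construction shows that the intersection lattice does not determine the cohomology jump loci of rank one local systems, their intersection cohomology, the length of their direct images, or the torsion in the homology of the Milnor fiber. This disproves a conjecture of Budur and Liu and answers a question of Denham and Suciu.

## 1. Introduction

Let $Q$ be a reduced product of $d$ linear forms on a complex vector space. Write $M=\{Q\ne0\}$, let $U$ be its projectivization, and let $F=\{Q=1\}$ be the Milnor fiber. A rank one local system $L$ on $M$ is given by its monodromies $t_H$ around the hyperplanes. It descends to $U$ when $\prod t_H=1$. The cohomology jump loci, or characteristic varieties, are
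$$\mathcal V^q(M)=\{L: H^q(M,L)\neq0\}.$$
An invariant is *combinatorial* if it depends only on the intersection lattice and the numbers $t_H$.

It is a long-standing problem whether the Betti numbers and the monodromy of $F$ are combinatorial. Budur and Liu [BL, §1.4] record the stronger folklore conjecture that the jump loci are combinatorial. They conjecture the same for the length of the perverse direct image of $L$ [BL, §1.3]. Denham and Suciu ask whether the torsion in $H_*(F,\mathbb Z)$ is combinatorial [DS, Question 1.2].

**Previous results.** The following are known to be combinatorial:

- the cohomology ring of $M$ [OS];
- the jump loci near the trivial local system [ESV];
- the Hodge spectrum of $F$ [BS];
- for line arrangements with at most triple points, the monodromy of $F$ [PS], and the length when all $t_H$ are equal [BL].

Xie, Yu and Zheng [XYZ] recently proved that the eigenvalues on $H^1(F)$ have order at most five for every essential line arrangement.

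In the negative direction, the fundamental group [Ry, AGV], its profinite completion [Su] and the Bernstein–Sato polynomial [W] are not combinatorial. Sugawara [Sug] showed that Milnor fiber homology is not combinatorial for *topological* line arrangements, in which the lines may be knotted spheres. To our knowledge, the questions above were open for complex arrangements in every degree.

**New results.** Put
$$\begin{aligned}Q_0={}&(y_1-x)(y_1-z)(y_1-4x)(y_1-4z)\\&\cdot\big(y_2^2-(2x+z)^2\big)\big(y_2^2-(2x-z)^2\big)\big(y_2^2-9(2x-z)^2\big)\\&\cdot\big(y_3^2-(x+2z)^2\big)\big(y_3^2-(x-2z)^2\big),\end{aligned}$$
$$Q_+=Q_0\cdot\big(9y_3^2-(x+2z)^2\big),\qquad Q_-=Q_0\cdot\big(y_3^2-9(x-2z)^2\big).$$

**Theorem A.** *The arrangements defined by $Q_+$ and $Q_-$ have isomorphic intersection lattices. The Betti numbers $(b_0,\dots,b_4)$ of their Milnor fibers are*
$$F_+:\ (1,15,99,344,4099),\qquad F_-:\ (1,15,99,342,4097).$$
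*The monodromy is trivial on $H^3(F_-,\mathbb C)$, and has $i$ and $-i$ as simple eigenvalues on $H^3(F_+,\mathbb C)$. For every $q\ge3$, the Betti number $b_q(F)$ is not combinatorial.*

**Theorem B.** *There are two lattice-isomorphic arrangements of 18 planes in $\mathbb P^3$, and sixth roots of unity $t_H\ne1$, equal on corresponding planes, such that*
$$\dim H^2(U_+,L)=1,\qquad H^2(U_-,L)=0.$$
*For every $q\geq 2$, the locus $\mathcal V^q$ is not combinatorial.*

**Theorem C.** *In Theorem B, let $j_\pm:M_\pm\to\mathbb C^4$ be the inclusions. Then*
$$\operatorname{length}\big(Rj_{+*}L[4]\big)=\operatorname{length}\big(Rj_{-*}L[4]\big)+1.$$
*The groups $IH^2(\mathbb P^3,L)$ have dimensions $1$ and $0$ respectively.*

**Theorem D.** *(a) There are two lattice-isomorphic arrangements of 20 hyperplanes in $\mathbb C^5$ such that $\mathcal V^3(M_+)$ contains a translated one-dimensional subtorus not contained in $\mathcal V^3(M_-)$.*

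*(b) There are two lattice-isomorphic arrangements of 69 hyperplanes in $\mathbb C^{19}$ such that $H_{17}(F_+,\mathbb Z)$ has 2-torsion and $H_*(F_-,\mathbb Z)$ has none.*

*Both pairs are defined over $\mathbb Q$.*

We do not decide whether $b_1(F)$, $b_2(F)$ or $\mathcal V^1$ is combinatorial. In particular, the questions for line arrangements remain open.

**Method.** We take fiber products of line arrangements over a common pencil of lines, as in the generalized parallel connections studied by Falk and Proudfoot [FP]. The lowest twisted cohomology group is then the space of invariants in a tensor product of hypergeometric local systems. We choose these from the dihedral case of Schwarz's list. Each of them depends on the choice of a square root. The product of the choices around a cycle is a sign, which the tensor invariants detect and the lattice does not.

## 2. Fiber products over a pencil

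### 2.1. Conventions

Coefficients lie in an algebraically closed field $k$. In Sections 4–6, $k=\mathbb C$.

For a nowhere vanishing function $f$ and $t\in k^*$, let $K_t(f)$ be the pullback by $f$ of the rank one local system on $\mathbb C^*$ with monodromy $t$. It is multiplicative in $f$ and in $t$, and constant factors of $f$ do not matter.

If $\operatorname{char}k\nmid d$, the eigenspace decomposition of the monodromy is [CS, DS]
$$H^q(F,k)=\bigoplus_{t^d=1}H^q(U,L_t),\qquad L_t=K_t(Q).\tag{1}$$
If $L$ descends to $U$, then $M\cong U\times\mathbb C^*$ gives
$$H^q(M,L)=H^q(U,L)\oplus H^{q-1}(U,L).\tag{2}$$

### 2.2. The Gassner local system

Let $m\geq 3$ and $t_1,\dots,t_m\in k^*\setminus\{1\}$. On the space of $m$-tuples $s$ of distinct complex numbers, let $V(t_1,\dots,t_m)$ be the local system with fibers
$$H^1\Big(\mathbb C\setminus\{s_1,\dots,s_m\},\ \bigotimes_aK_{t_a}(y-s_a)\Big).$$
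It has rank $m-1$, and the other cohomology groups vanish. It is invariant under translation of $s$. The substitution $y\mapsto\lambda y$ shows that replacing $s$ by $\lambda s$ tensors it with $K_{t_1\cdots t_m}(\lambda)$. We write $s_{ab}=s_a-s_b$.

Let $\delta$ be an embedded arc from $s_a$ to $s_b$ avoiding the other points. Let $T_\delta$ be the monodromy of the full twist along $\delta$. We use the following classical Picard–Lefschetz facts (compare [DM]).

**(G1)** We have $T_\delta v=v+f_\delta(v)e_\delta$, with $e_\delta\ne0$ and $f_\delta(e_\delta)=t_at_b-1$. Hence
$$T_\delta^2v=v+(1+t_at_b)f_\delta(v)e_\delta.$$

**(G2)** If $\delta$ and $\delta'$ are disjoint, then $f_\delta(e_{\delta'})=0$. If they meet exactly in one common endpoint, then $f_\delta(e_{\delta'})\neq0$. In the second case, a $T_{\delta'}$-stable subspace killed by $f_\delta$ is also killed by $f_{\delta'}$.

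**(G3)** If some arcs form an embedded tree with vertex set $\{s_1,\dots,s_m\}$, their forms $f_\delta$ have common kernel zero.

To check these facts, choose standard meridians $g_a$. A cocycle is an action of the $g_a$ on $k$ by affine maps $u\mapsto t_au+(1-t_a)p_a$. A cohomology class is therefore a tuple of fixed points $(p_a)\in k^m/k(1,\dots,1)$. The twist along the standard arc from $s_1$ to $s_2$ replaces $p_1,p_2$ by their images under $g_1g_2$. Thus
$$f_\delta=p_1-p_2,\qquad e_\delta=\big(t_1(t_2-1),\,1-t_1,\,0,\dots,0\big).\tag{3}$$
This gives (G1) and (G2). In (G3), the vanishing of all the $f_\delta$ says that all the fixed points coincide.

When $m=4$ and $t_1t_2t_3t_4=1$, the coefficient system extends over $y=\infty$. The residue there gives an exact sequence of local systems
$$0\to W\to V(t_1,\dots,t_4)\to k\to0,\tag{4}$$
where the fiber of $W$ is the twisted $H^1$ of $\mathbb P^1\setminus\{s_1,\dots,s_4\}$.

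### 2.3. The arrangements

A *block* is a set of at least three linear forms in $x,z$. Take blocks $\Lambda_1,\dots,\Lambda_n$ and a possibly empty set $\Lambda_0$ of pairwise nonproportional nonzero linear forms in $x,z$. They define the arrangement in $\mathbb C^{n+2}$ with hyperplanes
$$\ell=0\quad(\ell\in\Lambda_0),\qquad y_j=\ell\quad(\ell\in\Lambda_j,\ 1\le j\le n).$$
The *collision forms* are the elements of $\Lambda_0$ and the differences of two distinct elements of one block. Their zero sets are the *special lines* in $\mathbb C^2$. We label them by the *special points* $x/z\in\mathbb P^1$.

**Lemma 1.** *The labeled intersection lattice depends only on which collision forms are proportional.*

*Proof.* Given a set of hyperplanes, choose one member from each block that it meets, and subtract its equation from the others in that block. The rank of the set is the number of blocks met plus the rank of a set of collision forms. These forms lie in a two-dimensional space. ∎

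Let $B\subset\mathbb C^2$ be the complement of the special lines. Let $L$ be a rank one local system on $M$ with monodromy $\ne1$ around each hyperplane $y_j=\ell$.

Evaluating the forms of $\Lambda_j$ pulls back a Gassner system to a local system $V_j$ on $B$. It extends, with all its subsystems, across any special line on which the forms of $\Lambda_j$ stay distinct. Let $V_0=\bigotimes_{\ell\in\Lambda_0}K_{t_\ell}(\ell)$, and put
$$\mathbb V=V_0\otimes V_1\otimes\dots\otimes V_n.$$

At a special point, group the forms of a block by their values. Call the block *degenerate* there if the product of the monodromies in every group is $1$. A block having a group of size one is not degenerate.

**Lemma 2.** *Let $n\le3$, and consider the special points that are not zeros of elements of $\Lambda_0$.*

*(a) Suppose at most one block is degenerate at each of these points. Then $H^q(M,L)=0$ for $q<n$, and restriction embeds $H^n(M,L)$ in $H^0(B,\mathbb V)$.*

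*(b) Suppose no block is degenerate at any of these points. Suppose also that $\Lambda_0\ne\emptyset$, or that the product of the monodromies of some block is not $1$. Then the embedding is an isomorphism.*

*Proof.* The preimage $M^\circ\subset M$ of $B$ is a fiber bundle over $B$, whose fiber is a product of $n$ punctured lines. The Künneth formula and the Leray spectral sequence give
$$H^q(M^\circ,L)=H^{q-n}(B,\mathbb V).$$
We compare $M$ with $M^\circ$ by Gysin sequences. There are two kinds of strata in $M\setminus M^\circ$.

Over each special point under consideration there is a smooth divisor $D$, which is a product of $\mathbb C^*$ and $n$ punctured lines. Its local cohomology in degree $q$ is $H^{q-2}(D,L)$. Each nondegenerate block gives a factor with $H^0=0$. So this local cohomology vanishes for $q\le n$ in case (a), and for $q\le n+1$ in case (b).

If $\Lambda_0=\emptyset$, there is also the codimension two stratum $Z=(\mathbb C^*)^n$ over $x=z=0$. Its local cohomology $H^{q-4}(Z,L)$ vanishes for $q\le3$. In case (b) it vanishes for all $q$, because $L|_Z$ is nontrivial. ∎

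We need two more observations.

**Invariants and local monodromy.** An invariant of $\mathbb V$ is a morphism $\bigotimes_{h\ne j}V_h^\vee\to V_j$. If all $V_h$ with $h\neq j$ have trivial monodromy around a special line, so does the image of this morphism.

**Symmetric blocks.** Let $k=\mathbb C$ and $\Lambda_j=\{\pm\ell_1,\dots,\pm\ell_m\}$, with monodromy $t_a$ on both of $\pm\ell_a$. Pushing forward under $y\mapsto y^2$ gives $V_j=V_j^+\oplus V_j^-$. Here

- $V_j^+$ is the pullback of $V(t_1,\dots,t_m)$ by $(\ell_1^2,\dots,\ell_m^2)$;
- $V_j^-$ is the pullback of $V(-1,t_1,\dots,t_m)$ by $(0,\ell_1^2,\dots,\ell_m^2)$.

## 3. Dihedral local systems

Fix $\tau\in k^*$ with $\tau^2\ne1$, and put $\tau'=-\tau^{-1}$. The next lemma is a form of the classical dihedral solution of the hypergeometric equation. We need the exact rank one twists.

**Lemma 3.** *(a) Let $\nu$ be the double cover $\rho^2=s_{13}/s_{23}$. Then*
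$$V(\tau,\tau,\tau')\cong\nu_*\Big(K_{-1}(s_{23})\otimes K_\tau\big(s_{23}(1+\rho)^2\big)\Big).$$

*(b) Let $\nu$ be the double cover $\rho^2=s_{13}s_{24}/(s_{23}s_{14})$. The subsystem $W\subset V(\tau,\tau,\tau',\tau')$ satisfies*
$$W\cong\nu_*\Big(K_{-1}(s_{23}s_{24})\otimes K_\tau\big(s_{14}s_{23}(1+\rho)^2/s_{34}^2\big)\Big).$$

*Proof.* (a) Use the coordinates $s_3$, $s_{23}$ and $\lambda=s_{13}/s_{23}$. Since $\tau^2\tau'=-\tau$, the left side is $K_{-\tau}(s_{23})\otimes H$ for a rank two system $H$ on the $\lambda$-line minus $\{0,1\}$. By (G1), and by rescaling near $\infty$, the characteristic polynomials of $H$ at $0,1,\infty$ are
$$X^2-1,\qquad (X-1)(X-\tau^2),\qquad X^2-\tau^{-2}.$$

The right side is $K_{-\tau}(s_{23})\otimes H'$ with $H'=\nu_*K_{\tau^2}(1+\rho)$. The system $H'$ has the same three characteristic polynomials. It is irreducible because $K_{\tau^2}(1+\rho)\not\cong K_{\tau^2}(1-\rho)$.

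For two invertible $2\times2$ matrices, the trace of any word is determined by their determinants, their traces and the trace of their product. So $H$ and $H'$ have the same characteristic polynomial on every loop. They are isomorphic by the Brauer–Nesbitt theorem.

(b) Put $\eta=1/(y-s_4)$ and $s'_a=1/s_{a4}$ for $a\le3$. Then $y-s_a=-s_{a4}(\eta-s'_a)/\eta$. The contributions of the denominators $\eta$ cancel, because the four monodromies have product $1$. Hence $W$ is $K_\tau(s_{14}s_{24})\otimes K_{\tau'}(s_{34})$ tensored with the pullback of $V(\tau,\tau,\tau')$ by $s'$. Now substitute
$$s'_{13}=-\frac{s_{13}}{s_{14}s_{34}},\qquad s'_{23}=-\frac{s_{23}}{s_{24}s_{34}}$$
in (a). ∎

In all our examples $0$ and $\infty$ are special points. From now on $\nu:\widetilde B\to B$ is the double cover
$$r^2=x/z.$$
For rank one systems $\psi,\psi'$ on $\widetilde B$, the projection formula gives
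$$\nu_*\psi\otimes\nu_*\psi'=\bigoplus_{\sigma=\pm1}\nu_*\big(\psi(z,r)\otimes\psi'(z,\sigma r)\big).\tag{5}$$
The space $H^0(B,\nu_*\psi)$ is one-dimensional if $\psi$ is trivial, and zero otherwise.

Let $u,v\in\mathbb C^*$ with $u^2\neq v^2$. We use two kinds of block.

**The four-line block** $\Lambda(u,v)$ is
$$(s_1,s_2,s_3,s_4)=\big(x,\ u^2z,\ (u/v)x,\ uvz\big).$$
Its collision forms satisfy
$$s_{13}\propto x,\quad s_{24}\propto z,\quad s_{12}\propto x-u^2z,\quad s_{34}\propto x-v^2z,\quad s_{14}\propto s_{23}\propto x-uvz.$$
In Lemma 3(b) we get $\rho^2=(u-v)^2xz/(x-uvz)^2$. So we may take
$$\rho=\frac{(v-u)r}{r^2-uv},\qquad1+\rho=\frac{(r-u)(r+v)}{r^2-uv}.$$
With monodromies $(\tau,\tau,\tau',\tau')$, this gives
$$W\cong K_{-1}\big(z(x-uvz)\big)\otimes\nu_*K_{\tau^2}\Big(\frac{r-u}{r-v}\Big).\tag{6}$$

**The six-line block** $\Lambda'(u,v)$ is $\{\pm\beta,\pm c\alpha,\pm\alpha\}$, where
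$$\alpha=x-uvz,\qquad\beta=x+uvz,\qquad c=\frac{u+v}{u-v}.$$
Up to scalars, its collision forms are $\alpha$, $\beta$ and
$$\beta+\alpha\propto x,\quad\beta-\alpha\propto z,\quad c\alpha-\beta\propto x-u^2z,\quad c\alpha+\beta\propto x-v^2z.$$
Take $k=\mathbb C$, and let all six monodromies equal $\tau=\pm i$, so that $\tau'=\tau$. Apply Lemma 3(a) to $(s_1,s_2,s_3)=(\beta^2,c^2\alpha^2,\alpha^2)$. Here $s_{13}=4uvxz$ and $s_{23}=4uv\alpha^2/(u-v)^2$, so $\rho$ is the same as above. We obtain
$$V^+\cong\nu_*K_{-1}\big(z(r-u)(r+v)\big).\tag{7}$$

For either block, replacing $v$ by $-v$ leaves the collisions at $0,\infty,u^2,v^2$ unchanged. It moves only the collisions at $\pm uv$.

## 4. Proof of Theorem A

Let $\varepsilon=\pm1$. After rescaling $y_2$, the arrangement $Q_\varepsilon=0$ has $\Lambda_0=\emptyset$ and blocks
$$\Lambda_1=\Lambda(2,\tfrac12),\qquad\Lambda_2=\Lambda'(\tfrac12,1),\qquad\Lambda_3=\Lambda'(2,-\varepsilon).$$
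The table lists the special points and the number of distinct values taken there by each block.

| $x/z$ | $0$ | $\infty$ | $1$ | $4$ | $\frac14$ | $\frac12$ | $-\frac12$ | $-2\varepsilon$ | $2\varepsilon$ |
|---|---|---|---|---|---|---|---|---|---|
| $\Lambda_1$ | 3 | 3 | 2 | 3 | 3 | 4 | 4 | 4 | 4 |
| $\Lambda_2$ | 4 | 4 | 4 | 6 | 4 | 3 | 5 | 6 | 6 |
| $\Lambda_3$ | 4 | 4 | 4 | 4 | 6 | 6 | 6 | 3 | 5 |

Changing $\varepsilon$ only interchanges the points $\pm2$, where the first two blocks have no collisions. By Lemma 1, the lattices are isomorphic.

Fix $t\neq1$ with $t^{16}=1$, and let $L=L_t$.

**Lemma 4.** *Let $j\in\{2,3\}$. Let $N\subset V_j$ be a subsystem with trivial monodromy around the lines $\alpha=0$ and $\beta=0$ of that block. Then $N\subset V_j^+$. If $t^2\ne-1$, then $N=0$.*

*Proof.* The projections $N^\pm$ of $N$ to $V_j^\pm$ satisfy the same hypothesis. Note that $c$ is real.

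For $V_j^-$, restrict to $\alpha=1$. The four points are $0,1,c^2,\beta^2$. Choose a base point with $\beta^2$ in the upper half-plane. Join $\beta^2$ to $0,1,c^2$ by segments $\delta_0,\delta_1,\delta_2$. A meridian of $\beta=0$ acts by
$$T_{\delta_0}^2v=v+(1-t)f_{\delta_0}(v)e_{\delta_0},$$
so $f_{\delta_0}$ kills $N^-$. The twists $T_{\delta_1}$ and $T_{\delta_2}$ come from loops in the $\beta$-line, so they preserve $N^-$. By (G2) and (G3), $N^-=0$.

For $V_j^+$, restrict to $\beta=1$ and take $\alpha$ small and positive. The three points are $1,c^2\alpha^2,\alpha^2$. Let $\delta$ be the segment between the last two, and let $\delta'$ be the segment from the larger of them to $1$. A meridian of $\alpha=0$ acts by
$$T_\delta^2v=v+(1+t^2)f_\delta(v)e_\delta.$$
Increasing $\alpha$ to the first collision shows that $T_{\delta'}$ preserves $N^+$. If $t^2\ne-1$, then (G2) and (G3) give $N^+=0$. ∎

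Only $\Lambda_2$ has collisions at $\pm\frac12$, and only $\Lambda_3$ has collisions at $\pm2$. So Lemma 4 and the observation on invariants in §2.3 give
$$H^0(B,\mathbb V)=\begin{cases}0&\text{if }t\ne\pm i,\\ H^0(B,V_1\otimes V_2^+\otimes V_3^+)&\text{if }t=\pm i.\end{cases}$$

Let $t=\pm i$, and let $W_1\subset V_1$ be as in (4). Formulas (6) and (7) give
$$\begin{aligned}W_1&=\nu_*K_{-1}\big((r^2-1)(r-2)(r-\tfrac12)\big),\\ V_2^+&=\nu_*K_{-1}\big(z(r-\tfrac12)(r+1)\big),\\ V_3^+&=\nu_*K_{-1}\big(z(r-2)(r-\varepsilon)\big).\end{aligned}$$
By (5), $V_2^+\otimes V_3^+$ has no invariants. So by (4) we may replace $V_1$ by $W_1$. By (5) again, $\dim H^0(B,\mathbb V)$ is the number of pairs of signs $\sigma,\sigma'$ for which
$$(r^2-1)(r-2)(r-\tfrac12)\cdot(r-\tfrac\sigma2)(r+\sigma)\cdot(r-2\sigma')(r-\varepsilon\sigma')$$
is a square. The roots $\frac12$ and $2$ force $\sigma=\sigma'=1$. The remaining factor $(r^2-1)(r+1)(r-\varepsilon)$ is a square exactly when $\varepsilon=1$.

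The only possible degenerate block is $\Lambda_1$ at $x/z=1$, and it is degenerate only for $t=-1$. So Lemma 2(a) applies for all our $t$. Lemma 2(b) applies for $t=\pm i$, since then $t^6\ne1$. Using (2), we find that $H^q(U,L_t)=0$ for $q\le2$, and
$$\dim H^3(U,L_t)=\begin{cases}1&\text{if }\varepsilon=1\text{ and }t=\pm i,\\0&\text{otherwise.}\end{cases}\tag{8}$$
The summand $t=1$ in (1) is combinatorial. This proves the statement about monodromy, and shows that $b_3(F_+)=b_3(F_-)+2$.

To get the numerical values, stratify $U$ by the value of $x/z$, with one more stratum $x=z=0$. By the table, the reduced characteristic polynomial is
$$\begin{aligned}&(X-8)(X-4)(X-6)^2+2(X-3)(X-4)^2+(X-2)(X-4)^2\\&\quad+2(X-3)(X-4)(X-6)+2(X-4)(X-6)(2X-8)+(X-1)^2\\&=X^4-15X^3+99X^2-342X+497.\end{aligned}$$
So $U$ has Betti numbers $1,15,99,342,497$ and Euler characteristic $240$. The Betti numbers of $F_\pm$ now follow from (1), (8) and $\chi(F)=16\cdot240$.

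Finally, multiply $Q_\varepsilon$ by $\prod_{h=1}^m(u_h^4-v_h^4)$ in $2m$ new variables. For $t\neq1$, the twisted cohomology of each new factor is zero unless $t^4=1$, and in that case it begins in degree one. By the Künneth formula, (2) and (8), an eigenvalue $t\ne1$ occurs on $H^{3+m}$ of the new Milnor fiber if and only if $\varepsilon=1$ and $t=\pm i$. So $b_{3+m}(F)$ is not combinatorial. ∎

## 5. Proof of Theorem B

Let $\omega=e^{2\pi i/3}$ and $\theta=1+2\omega=\sqrt{-3}$. Take $\tau=\omega$, so that $\tau'=-\omega^2$. Put
$$\ell_1=x-z,\quad\ell_2=\theta(x-z),\quad\ell_3=\theta(x+z)+2x,\quad\ell_4=\theta(x+z)-2z.$$
The arrangement and the local system are as follows.

- $\Lambda_1=\Lambda(1,\varepsilon\omega)$, with monodromies $(\tau,\tau,\tau',\tau')$.
- $\Lambda_2=\{\pm\ell_1,\dots,\pm\ell_4\}$, with monodromy $\tau$ on $\pm\ell_1,\pm\ell_2$ and $\tau'$ on $\pm\ell_3,\pm\ell_4$.
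- $\Lambda_0$ consists of the six linear forms appearing in
$$V_0=K_{-1}\big(z(x-\varepsilon\omega z)(x+\theta z)(\theta x-z)\big)\otimes K_\omega\Big(\frac{x+z}{x-\omega^2z}\Big).$$

There are 18 hyperplanes, and the product of all the monodromies is $1$.

For $s_a=\ell_a^2$ one has
$$\begin{aligned}s_{12}&=4(x-z)^2,&s_{34}&=-8\omega^2(x+z)(x-\omega^2z),\\ s_{13}&=-4(x+z)(\theta x-z),&s_{24}&=-8\omega z(\theta x-z),\\ s_{14}&=4(x+z)(x+\theta z),&s_{23}&=8\omega^2x(x+\theta z).\end{aligned}$$
Neither these polynomials nor the $\ell_a$ vanish at $x/z=\pm\omega$. So the point $\varepsilon\omega$ is distinct from all the other special points, which do not depend on $\varepsilon$. By Lemma 1, the two lattices are isomorphic.

The special points outside $\Lambda_0$ are $0,1$ and the zeros of $\ell_3$ and $\ell_4$. At each of them, both blocks have a group of size one. Lemma 2(b) and (2) give
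$$H^0(U,L)=H^1(U,L)=0,\qquad H^2(U,L)=H^0(B,\mathbb V).$$

Let $W_1\subset V_1$ and $W_2\subset V_2^+$ be as in (4).

**Lemma 5.** $H^0(B,\mathbb V)=H^0(B,V_0\otimes W_1\otimes W_2)$.

*Proof.* A meridian of $x=\varepsilon\omega z$ acts by $-1$ on $V_0\otimes V_2$. So (4) gives
$$H^0(B,\mathbb V)=\operatorname{Hom}(E,V_2),\qquad E=(V_0\otimes W_1)^\vee.$$
By (6), $E$ is irreducible of rank two. Hence $\operatorname{Hom}(E,V_2^+)=\operatorname{Hom}(E,W_2)$.

It remains to exclude a subsystem $N\subset V_2^-$ isomorphic to $E$. Such an $N$ has trivial monodromy around $\ell_3=0$, and monodromy $-1$ around $\theta x=z$.

Consider the path $\ell_1=1$, $\ell_3=-h$, for $0<h<1$. It runs from the line $\ell_3=0$ to the line $\theta x=z$. Since $\omega\ell_1+\omega^2\ell_3+\ell_4=0$, the five points defining $V_2^-$ along this path are
$$0,\qquad s_1=1,\qquad s_2=-3,\qquad s_3=h^2,\qquad s_4=\tfrac14\big((1-h)-\theta(1+h)\big)^2.$$
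The point $s_4$ stays in the open lower half-plane. So transport along the path preserves the real segments $\delta_0=[0,s_3]$ and $\delta=[s_3,s_1]$.

At $h=0$, the local monodromy is $T_{\delta_0}^2$. Since $\tau'\neq1$, (G1) shows that $f_{\delta_0}$ kills $N$.

At $h=1$, the local monodromy is $T_\delta T_{\delta'}$, where $\delta'$ is a short arc from $s_2$ to $s_4$. Its $(-1)$-eigenspace lies in the span of $e_\delta$ and $e_{\delta'}$. Since $N$ has rank two, it contains $e_\delta$. But $f_{\delta_0}(e_\delta)\ne0$ by (G2), a contradiction. ∎

We compute $W_2$ by Lemma 3(b). The formulas for the $s_{ab}$ allow us to take
$$\rho=\frac{\omega(\theta r^2-1)}{r(r^2+\theta)},\qquad1+\rho=\frac{(r-1)^2(r-\omega)}{r(r^2+\theta)}.$$
Up to a constant,
$$\frac{s_{14}s_{23}(1+\rho)^2}{s_{34}^2}=\frac{z^3(r-1)^4(r-\omega)^2}{(x+z)(x-\omega^2z)^2}.$$
Cubes are trivial in $K_\omega$, and $xz=(rz)^2$ is a square on $\widetilde B$. Therefore
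$$W_2=K_{-1}\big((x+\theta z)(\theta x-z)\big)\otimes K_\omega\Big(\frac{x-\omega^2z}{x+z}\Big)\otimes\nu_*K_\omega\Big(\frac{r-1}{r-\omega}\Big).$$
By (6),
$$W_1=K_{-1}\big(z(x-\varepsilon\omega z)\big)\otimes\nu_*K_\omega\Big(\frac{r-\varepsilon\omega}{r-1}\Big).$$
The rank one factors cancel against $V_0$, and (5) gives
$$V_0\otimes W_1\otimes W_2=\bigoplus_{\sigma=\pm1}\nu_*K_\omega\Big(\frac{r-\varepsilon\omega}{r-1}\cdot\frac{r-\sigma}{r-\sigma\omega}\Big).$$
A summand has invariants exactly when $\sigma=\varepsilon=1$. This proves the statement about $H^2$.

For $q>2$, take the product with $q-2$ copies of four lines in $\mathbb C^2$, with all monodromies $i$, and apply the Künneth formula. ∎

## 6. Proof of Theorem C

Keep the notation of Section 5. Let $P$ be the direct image of $L[3]$ from $U$ to $\mathbb P^3$, and let $I=IC(\mathbb P^3,L)\subset P$. For a perverse sheaf $S$ on $\mathbb P^3$, put $h^a(S)=\dim H^a(\mathbb P^3,S)$. All monodromies have finite order, so weights and the hard Lefschetz theorem are available [BBD, Sa].

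**Step 1. We have $h^a(I)=0$ for $|a|\ge2$, and $h^{\pm1}(I)=\dim H^2(U,L)$.**

All $t_H\ne1$, so $P/I$ is supported in dimension at most one. Hence $H^a(\mathbb P^3,P/I)=0$ for $a<-1$. It follows that $H^a(\mathbb P^3,I)$ embeds in $H^{a+3}(U,L)$ for $a\le-1$.

By Lemma 5, restriction to a fiber over $B$ embeds $H^2(U,L)$ in the fiber of $W_1\otimes W_2$. Each fiber of $W_j$ is the $H^1$ of a punctured $\mathbb P^1$ with nontrivial monodromy at every puncture, so it is pure of weight one. Thus $H^2(U,L)$ is pure of weight two.

On the other hand, $P/I$ has weights at least four, so $H^{-1}(\mathbb P^3,P/I)$ has weights at least three. The map $H^2(U,L)\to H^{-1}(\mathbb P^3,P/I)$ is therefore zero. This gives $IH^2(\mathbb P^3,L)=H^2(U,L)$. The positive degrees follow by hard Lefschetz.

**Step 2. The composition factors of $P/I$ for $\varepsilon=\pm1$ correspond bijectively, with equal numbers $h^a$.**

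We use [BL, Theorems 1.1 and 1.5] in a generic affine chart. In dimension three with all $t_H\ne1$, these theorems describe the composition factors of $P$. Each flat $Y$ contributes the intersection complex of a rank one system on $Y$, whose monodromies are combinatorially specified products of the $t_H$. Its multiplicity is $\dim H^{\operatorname{codim}Y}(M_Y,L)$, where $M_Y$ is the complement of the central arrangement transverse to $Y$.

For a line $Y$, the multiplicity and the numbers $h^a$ are computed on punctured projective lines, and are combinatorial.

For a point $Y$, the multiplicity is zero unless $L$ descends to $\mathbb PM_Y$. In that case it equals $\chi(\mathbb PM_Y)+\dim H^1(M_Y,L)$. So it is enough to show that $H^1(M_Y,L)=0$. Removing further hyperplanes is injective on $H^1$, and we use this in both cases below.

If $Y$ lies on $x=z=0$, the local arrangement consists of $\Lambda_0$ and one block $\Lambda_j$. Then $H^1(M_Y,L)$ embeds in $H^0(B,V_0\otimes V_j)$. This is zero, because the monodromy is $-1$ around $\theta x=z$ when $j=1$, and around $x=\varepsilon\omega z$ when $j=2$.

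At any other point $Y$, there are local coordinates in which the hyperplanes have the forms $\eta_1=a\xi$, $\eta_2=b\xi$, and possibly $\xi=0$. Both blocks occur, since the rank is three. Removing $\xi=0$ leaves the product of $\mathbb C^*$ and two punctured lines, and $L$ is nontrivial on both of these lines. So $H^1=0$ by the Künneth formula.

**Step 3. Passing to the cone.**

Let $S$ be a composition factor of $P$. Let $\widetilde S$ be its pullback to $\mathbb C^4\setminus0$, shifted by one. It is a simple perverse sheaf. Let $\kappa:\mathbb C^4\setminus0\to\mathbb C^4$ be the inclusion. In the Grothendieck group,
$$[R\kappa_*\widetilde S]=[\kappa_{!*}\widetilde S]+m_S[\mathbb C_0]$$
for some integer $m_S$.

The stalk of $R\kappa_*\widetilde S$ at $0$ has Euler characteristic zero, because $\mathbb C^4\setminus0$ is a $\mathbb C^*$-bundle over $\mathbb P^3$. The stalk of $\kappa_{!*}\widetilde S$ is its truncation to degrees $a\le-1$. By the Gysin sequence and hard Lefschetz, the dimension in such a degree is $h^{a+1}(S)-h^{a-1}(S)$. Taking Euler characteristics gives $m_S=h^0(S)-h^{-1}(S)$. Hence
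$$\operatorname{length}\big(Rj_*L[4]\big)=\sum_S\big(1+h^0(S)-h^{-1}(S)\big),$$
where $S$ runs over the composition factors of $P$, with multiplicity.

By Step 2, the terms with $S\ne I$ do not depend on $\varepsilon$. The number $\chi(\mathbb P^3,P)=-\chi(U)$ is combinatorial, so $\chi(\mathbb P^3,I)$ does not depend on $\varepsilon$ either. By Step 1,
$$h^0(I)-h^{-1}(I)=\chi(\mathbb P^3,I)+\dim H^2(U,L).$$
By Theorem B, the length for $\varepsilon=1$ exceeds the length for $\varepsilon=-1$ by one. ∎

## 7. Proof of Theorem D

Take the blocks
$$\Lambda_1=\Lambda(1,2),\qquad\Lambda_2=\Lambda(2,3),\qquad\Lambda_3=\Lambda(3,\varepsilon).$$
Let $\Lambda_0$ contain one form for each of the eight special points $0,\infty,1,4,9,2,6,3\varepsilon$. This gives 20 hyperplanes in $\mathbb C^5$. By Lemma 1, the lattice does not depend on $\varepsilon$.

Whenever all the block monodromies differ from $1$, Lemma 2 gives $H^q(M,L)=0$ for $q<3$ and $H^3(M,L)=H^0(B,\mathbb V)$.

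**Lemma 6.** *(i) For any monodromies $t_a\neq1$, we have $H^0(B,V_1)=0$.*

*(ii) Let $k=\mathbb C$, and let the monodromies of $\Lambda_1$ be $(t,t,t^{-1},t^{-1})$ with $t\neq 1$. Then no nonzero subsystem of $V_1$ has trivial monodromy around $x=2z$.*

*Proof.* Start at $z=1$ with $x$ slightly larger than $2$. There $s_2<s_3<s_4<s_1$.

(i) Move through real points $(x,z)$, passing the special lines along small half-circles. The pairs $34,24,13,12$ cross one at a time, at $x/z=4,\infty,0,1$. By (3), an invariant class has $p_a=p_b$ when $s_a$ and $s_b$ cross. Then $g_a$ and $g_b$ have a common fixed point, so the crossing leaves the tuple $(p_1,\dots,p_4)$ unchanged. Hence all four coordinates are equal, and the class is zero.

(ii) Let $\delta=[s_2,s_3]$, $\delta'=[s_4,s_1]$ and $\delta''=[s_3,s_4]$. Put
$$\varphi=(1-t_2)(p_2-p_3),\qquad\varphi'=(1-t_4)(p_4-p_1).$$
Since $t_2t_3=t_4t_1=1$, the maps $g_2g_3$ and $g_4g_1$ are the translations by $\varphi$ and $\varphi'$. Hence $W_1=\ker(\varphi+\varphi')$. By (3), the fixed space of the local monodromy $T_\delta T_{\delta'}$ at $x=2z$ is $\ker(\varphi-\varphi')$.

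Let $N$ be a subsystem fixed pointwise by this monodromy. Then $f_\delta$ and $f_{\delta'}$ kill $N\cap W_1$. This subspace is stable under $T_{\delta''}$, the monodromy at $x=4z$. By (G2) and (G3), $N\cap W_1=0$. So $N$ embeds in the constant system $V_1/W_1$, and $N=0$ by (i). ∎

**Proof of (a).** Let $k$ be arbitrary and $\tau^2\neq1$. Give each block the monodromies $(\tau,\tau,\tau',\tau')$, and put
$$V_0=K_{-1}\big(z(x-2z)(x-6z)(x-3\varepsilon z)\big).$$
Call the resulting local system $L(\tau)$. We claim that
$$\dim H^3(M,L(\tau))=\begin{cases}1&\text{if }\varepsilon=1,\\0&\text{if }\varepsilon=-1.\end{cases}\tag{9}$$

By (4), $\mathbb V$ has a filtration with graded pieces $V_0\otimes\bigotimes_{j\in J}W_j$, for $J\subset\{1,2,3\}$. The piece with $J=\{1,2,3\}$ is a subsystem of $\mathbb V$. By (5) and (6), it equals
$$\bigoplus_{\sigma,\sigma'=\pm1}\nu_*K_{\tau^2}\Big(\frac{r-1}{r-2}\cdot\frac{r-2\sigma}{r-3\sigma}\cdot\frac{r-3\sigma'}{r-\varepsilon\sigma'}\Big).$$
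A summand has invariants exactly when $\sigma=\sigma'=\varepsilon=1$.

If $J$ is nonempty and proper, one of the points $r=\pm1,\pm2,\pm3$ occurs exactly once in each of the corresponding products. So these pieces have no invariants.

Finally, suppose an invariant of $\mathbb V$ has nonzero image in the top quotient $V_0$. Then $V_0$ is trivial, and the image of the invariant in $V_0\otimes V_1=V_1$ is nonzero. This contradicts Lemma 6(i), and proves (9).

The local systems $L(\tau)$, for $\tau\in\mathbb C^*$, form a translated subtorus. Since $\mathcal V^3$ is closed, (a) follows from (9).

**Proof of (b).** We use the polarization construction of Denham and Suciu [DS]. Assign multiplicities $(1,1,5,5)$ to each block, $12$ to the hyperplane $x=0$, and $3$ to the other seven members of $\Lambda_0$. The total is $69=3\cdot23$.

For each of the 14 hyperplanes $f=0$ of multiplicity $m\ge3$, add a new variable $w$ and the hyperplanes $w=hf$ for $1\le h\le m-1$. This gives reduced arrangements of 69 hyperplanes in $\mathbb C^{19}$. They are iterated parallel connections with pencils of lines, so their lattices are again isomorphic. Write $\widehat U$ for the projective complement and $F_\varepsilon$ for the Milnor fiber.

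In the coordinates $w/f$, the new complement is
$$M\times\prod\big(\mathbb C\setminus\{1,\dots,m-1\}\big).$$
The local system with all monodromies $t$ is an exterior product. Its factor $L^{(t)}$ on $M$ has monodromy $t^m$ around a hyperplane of multiplicity $m$.

Let $t^{69}=1$ and $t\ne1$. Each of the 14 new factors has cohomology only in degree one, of dimension $m-2>0$. So $H^q(\widehat U,L_t)=0$ for $q<17$, and $H^{17}(\widehat U,L_t)\ne0$ if and only if $H^3(M,L^{(t)})\ne0$. There are three cases to consider.

- Suppose $t^3\ne1$. The monodromy of $\mathbb V$ around $x=2z$ has eigenvalues $t^3$ and $t^9$. Both differ from $1$, so $H^3(M,L^{(t)})=0$.
- Suppose $t$ has order three and $k=\mathbb C$. Then $V_0$ is trivial, and the blocks have monodromies $(t,t,t^{-1},t^{-1})$. Only $V_1$ has monodromy around $x=2z$. By Lemma 6(ii) and §2.3, $H^3(M,L^{(t)})=0$.
- Suppose $t$ has order three and $k=\overline{\mathbb F}_2$. Then $L^{(t)}=L(t)$. By (9), $H^3(M,L^{(t)})\ne0$ exactly when $\varepsilon=1$.

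The integral cohomology of $\widehat U$ is torsion-free. By (1), for $q\le17$ we therefore have
$$\dim H^q(F_\varepsilon,\mathbb F_2)=b_q(\widehat U)=\dim H^q(F_\varepsilon,\mathbb Q),$$
with one exception: the left side is strictly larger when $\varepsilon=1$ and $q=17$.

By the universal coefficient theorem, $H_{17}(F_+,\mathbb Z)$ has 2-torsion, and $H_q(F_-,\mathbb Z)$ has none for $q\le17$. Since $F_-$ is affine of dimension 18, its homology is free in degree 18 and zero above. ∎
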